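\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\WL}{\mathbf{WL}}
\newcommand{\Def}{\mathbf{Def}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{question}{Question}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The weak Leopoldt conjecture for projective towers]{On the weak Leopoldt conjecture for the projective towers of elliptic curves and modular forms}
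\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weak Leopoldt conjecture is known for $p$-adic Lie extensions that contain the cyclotomic $\Z_p$-extension. We prove it, for every prime $p$, for the extensions cut out by the projective $p$-adic representations of non-CM Hilbert modular forms and of non-CM elliptic curves over totally real and CM fields. These extensions contain no $\Z_p$-extension of any number field.

For an elliptic curve it follows that the field of definition of all cyclic $p^n$-isogenies has Leopoldt defect $O(D^{2/3})$, where $D$ is its degree. Transcendence methods bound the defect by a constant multiple of $D$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. Leopoldt's conjecture predicts that multiplicatively independent units of a number field stay independent $p$-adically. Its weak form concerns infinite extensions, and serves as a standing hypothesis in much of Iwasawa theory. In this article we prove the weak form for the basic examples of extensions whose Galois group has a semisimple Lie algebra.

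\subsection{Defects and towers.}
The \emph{Leopoldt kernel} of a number field $F$ is the kernel of the map from $\OO_F^\times\otimes\Z_p$ to the pro-$p$ completion of $\prod_{v\mid p}\OO_{F_v}^\times$. Its $\Z_p$-rank is the \emph{Leopoldt defect} $\delta(F)$, and Leopoldt's conjecture says that $\delta(F)=0$.

Let $S$ be a finite set of places of $F$ containing those above $p$ and $\infty$. Let $F_S$ be the maximal extension of $F$ unramified outside $S$, and put $G_{F,S}=\Gal(F_S/F)$. Representations are continuous, on finite-dimensional vector spaces over a finite extension $L$ of $\Q_p$, and we write
$$
h^2(F,V)=\dim_L H^2(G_{F,S},V).
$$
By class field theory, $\delta(F)=h^2(F,\Q_p)$; see \cite[\S10.3]{NSW}.

\begin{dfn}
A tower over $F$ is a totally imaginary Galois extension $F_\infty/F$, contained in some $F_S$, whose group $G$ is a $p$-adic Lie group of dimension $d\ge1$. We choose an open normal uniform pro-$p$ subgroup $H$ of $G$, and call the fixed field $F_n$ of $H_n=H^{p^n}$ the $n$-th layer.
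\end{dfn}

Thus $[F_n:F_0]=p^{dn}$. As $H$ is torsion free, all layers are totally imaginary.

\subsection{The conjecture.}
We attach two statements to a tower.
\medskip

\noindent $\WL$: The group $H^2(\Gal(F_S/F_\infty),\Q_p/\Z_p)$ is zero.
\medskip

\noindent $\Def$: We have $\delta(F_n)=O([F_n:F]^{1-1/d})$ as $n\to\infty$.
\medskip

They are equivalent, essentially by a theorem of Harris \cite{Harris}; Proposition \ref{prop:equivalence} below gives a proof. In particular, Leopoldt's conjecture for all the layers would imply the following.

\begin{conj}[Weak Leopoldt conjecture]\label{conj}
Statement $\WL$ holds for every tower.
\end{conj}

For its role in the structure theory of Iwasawa modules, see \cite{NQD,Jannsen,OV}.

\subsection{Results.}
Given a two-dimensional representation $\rho$ of the absolute Galois group $G_K$ of a number field $K$, we let $K_\infty$ be the extension cut out by $G_K\to\PGL_2(L)$, and call it the \emph{projective tower} of $\rho$. By a Hilbert newform we mean a regular algebraic cuspidal automorphic representation of $\GL_2$ over a totally real field. This includes the classical newforms of weight at least $2$.

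\begin{thm}\label{thm:real}
Let $K$ be a totally real or CM field. Let $\rho$ be the restriction to $G_K$ of a $p$-adic representation attached to a non-CM Hilbert newform, or to a non-CM elliptic curve, over a totally real subfield of $K$. Then $\WL$ holds for the projective tower of $\rho$.
\end{thm}

\begin{thm}\label{thm:cm}
Let $E$ be a non-CM elliptic curve over a CM field $K$. Then $\WL$ holds for the projective tower of $V_pE$.
\end{thm}

There is no condition on $p$, on the residual representation, or on the behaviour of $\rho$ at the places above $p$.

In both theorems the projective image of $\rho$ is Zariski dense in $\PGL_2$; see \cite{Serre} and \cite[Appendix B]{Nekovar}. The Lie algebra of $\Gal(K_\infty/K)$ is therefore semisimple, and no layer has a $\Z_p$-extension inside $K_\infty$. For an elliptic curve the group is open in $\PGL_2(\Z_p)$, so $d=3$ and we obtain:

\begin{cor}\label{cor:defect}
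Let $E$ be a non-CM elliptic curve over a totally real or CM field $K$. Let $K[p^n]$ be the smallest extension of $K$ over which all cyclic subgroups of $E$ of order $p^n$ are defined. Then
$$
\delta(K[p^n])=O(p^{2n}),
$$
while the unit rank of $K[p^n]$ has order of magnitude $p^{3n}$.
\end{cor}

In section \ref{section:further} we deduce that Leopoldt's conjecture holds up to a \emph{bounded} error for a family of irreducible Artin representations of unbounded dimension. We do not prove Leopoldt's conjecture itself for any new field, and Conjecture \ref{conj} remains open for general towers.

\subsection{Relation with earlier work.}
Brumer \cite{Brumer} proved Leopoldt's conjecture for abelian extensions of $\Q$ and of imaginary quadratic fields. For a general field, Waldschmidt \cite{Waldschmidt} showed that the defect is at most half the unit rank. There are refinements for Galois fields, such as \cite{Laurent}, but for the fields of Corollary \ref{cor:defect} they still allow a defect proportional to the degree.

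Iwasawa \cite{Iwasawa} proved $\WL$ for the cyclotomic $\Z_p$-extension of any number field, and hence for any tower containing one. For other towers there are two standard sufficient conditions. The first is that $H$ be solvable and $\delta(F_0)=0$; see Greenberg \cite{Greenberg} for abelian $H$. It rests on a form of Nakayama's lemma due to Balister and Howson \cite{BH}, who also showed that this lemma fails for non-solvable $H$. The second is that $H^2(G_{F_0,S},\F_p)$ vanish, a condition of $p$-rationality type \cite{MN} that has to be checked field by field and often fails. To our knowledge, $\WL$ was known for the towers above only under special conditions of this second kind.

\subsection{The method.}
Leopoldt's conjecture for the layers is a statement about $h^2(F,V)$ for the representations $V$ of $G$ with finite image. We test $\WL$ on the symmetric powers
$$
V_j=\Sym^{2j}\rho\otimes(\det\rho)^{-j}
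$$
instead. This is possible because, modulo any power of $p$, the locally constant functions on $G$ are combinations of matrix coefficients of the $V_j$. The gain is that $V_j$ has distinct Hodge--Tate weights. Duality then bounds $h^2$ in terms of an adjoint Bloch--Kato Selmer group, and no $p$-adic regulator has to be shown to be non-zero. The Selmer groups in question vanish by theorems of Newton and Thorne \cite{NT} and of A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW}. These theorems, with potential automorphy, are the deep inputs. No transcendence theory is used.

For the cohomology of arithmetic groups, the control of all levels and all weights by one Iwasawa module was exploited by Calegari and Emerton \cite{CE}, Marshall \cite{Marshall} and Fu \cite{Fu}. The last two pass from the level to the weight, and we argue in the opposite direction. Lemma \ref{lem:density} is close to the notion of capture in \cite{CDP} and to the faithfulness theorems of \cite{AW}, but has a direct proof.

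\section{Proofs of the theorems}

Subsections \ref{sub:control}--\ref{sub:equivalence} apply to any tower $F_\infty/F$. We put $\Lambda=\Z_p[[G]]$, a Noetherian ring whose elements we regard as measures on $G$. For $\xi\in\Lambda$ and a representation $V$ of $G$, we write $\rk(\xi\mid V)$ for the rank of the operator $v\mapsto\int_G gv\,d\xi(g)$.

\subsection{A module that controls the second cohomology.}\label{sub:control}
The next lemma is standard, cf.\ \cite{Jannsen}. We prove it in a form that allows $p=2$ and real places of $F$.

\begin{lem}\label{lem:control}
Put $\Gamma=\Gal(F_S/F_0)$ and $\Delta=\Gal(F_0/F)$. There are a finitely generated right $\Lambda$-module $M$, with a $\Lambda$-linear action of $\Delta$, and natural $\Delta$-equivariant isomorphisms
$$
M\otimes_\Lambda A\cong H^2(\Gamma,A),
$$
where $A$ is any discrete $p$-primary $G$-module or any representation of $G$.
\end{lem}

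\begin{proof}
Since $F_0$ is totally imaginary, $\Gamma$ has $p$-cohomological dimension at most $2$. Its cohomology groups with finite $p$-primary coefficients are finite. See \cite[\S8.3]{NSW} for both facts.

Let $R$ run over the rings $(\Z/p^m)[G/U]$, with $U$ open and normal in $G$. Let $G$ act on $R$ by left multiplication and put $M_R=H^2(\Gamma,R)$. Right multiplication makes $M_R$ a right $R$-module. If $A$ is a finite left $R$-module, each $a\in A$ defines a map $R\to A$, and so we get a natural map
$$
M_R\otimes_RA\longrightarrow H^2(\Gamma,A).
$$
It is bijective for $A=R$, and both sides are right exact in $A$. Hence it is always bijective.

Put $M=\varprojlim M_R$. Taking for $A$ the quotient rings of $R$, we find $M\widehat\otimes_\Lambda R=M_R$. This group is finite for $R=\F_p[G/H]$, so $M$ is finitely generated by the topological Nakayama lemma. This proves the formula for finite $A$. For discrete $A$ take direct limits. For a representation, choose a stable lattice $T$, take the inverse limit over the $T/p^mT$, and invert $p$. Finally, $\Delta$ acts on the functor $A\mapsto H^2(\Gamma,A)$, which gives both the action on $M$ and the equivariance.
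\end{proof}

\begin{prop}\label{prop:measure}
Statement $\WL$ holds if and only if $\Hom_\Lambda(M,\Lambda)=0$. If it fails, there is a non-zero $\xi\in\Lambda$ such that
$$
h^2(F,V)\ge\rk(\xi\mid V)
$$
for every representation $V$ of $G$.
\end{prop}

\begin{proof}
Let $A$ be the module of continuous functions $G\to\Q_p/\Z_p$, with $G$ acting by right translation. Its Pontryagin dual is the right module $\Lambda$. By Lemma \ref{lem:control}, the Pontryagin dual of $H^2(\Gamma,A)$ is $\Hom_\Lambda(M,\Lambda)$.

Now decompose $A$ according to the cosets of $H$ in $G$. By Shapiro's lemma, $H^2(\Gamma,A)$ is a direct sum of copies of $H^2(\Gal(F_S/F_\infty),\Q_p/\Z_p)$, which $\Delta$ permutes simply transitively. This proves the first assertion. It also shows that, if $\WL$ fails, there is a non-zero $\Delta$-invariant homomorphism $u:M\to\Lambda$. Let $\xi$ be a non-zero element of its image. For any $V$, the map
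$$
u\otimes1:H^2(\Gamma,V)=M\otimes_\Lambda V\longrightarrow V
$$
is $\Delta$-invariant, and its image contains $\xi V$. Averaging over $\Delta$, we see that this image is already the image of $H^2(\Gamma,V)^\Delta=H^2(G_{F,S},V)$.
\end{proof}

\subsection{Ranks of measures.}
We use Kaplansky's $p$-adic Stone--Weierstrass theorem \cite{Kaplansky}: for a compact space $X$, an $L$-subalgebra of $C(X,L)$ that contains the constants and separates points is dense.

\begin{lem}\label{lem:rank}
Let $\mathcal W$ be a class of representations of $G$ over $L$ that contains the trivial one and is closed under direct sums and tensor products. Assume that the kernels of its members have trivial intersection. Then for every non-zero $\xi\in\Lambda$ there is $W\in\mathcal W$ such that
$$
\rk(\xi\mid V\otimes W)\ge\dim V
$$
for all representations $V$ of $G$ over $L$.
\end{lem}

\begin{proof}
We may assume that $\xi\notin p\Lambda$. There is then a coset $g_0U$ of an open normal subgroup $U\subseteq H$ of $G$ whose $\xi$-measure is a $p$-adic unit. Let $e$ be its characteristic function. The measure $e\xi$ has the form $g_0\nu$, where $\nu\in\Z_p[[U]]$ has unit augmentation. Since $\Z_p[[U]]$ is a local ring, $e\xi$ is a unit of $\Lambda$.

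The functions $g\mapsto\lambda(gw)$, with $W\in\mathcal W$, $w\in W$ and $\lambda\in W^*$, form an algebra to which Kaplansky's theorem applies. Choose such a function $f$ with $|f-e|<1$ on $G$. The measure $f\xi$ lies in $\OO_L[[G]]$ and is congruent to $e\xi$ modulo the maximal ideal of $\OO_L$. So it is a unit, and acts invertibly on every $V$. But its action on $V$ is
$$
v\longmapsto\int_G\lambda(gw)\,gv\,d\xi(g)=(1\otimes\lambda)\bigl(\xi(v\otimes w)\bigr),
$$
which factors through the action of $\xi$ on $V\otimes W$.
\end{proof}

\subsection{The statements $\WL$ and $\Def$.}\label{sub:equivalence}

\begin{prop}\label{prop:equivalence}
The following are equivalent:
\begin{enumerate}
\item Statement $\WL$ holds.
\item Statement $\Def$ holds.
\item $\delta(F_n)=o([F_n:F])$ as $n\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
$(1)\Rightarrow(2)$. This is the argument of \cite{Harris}. We may assume that $F=F_0$ and $G=H$. Then $\Lambda$ is a Noetherian domain, and the graded ring of $\F_p[[H]]$ is $\F_p[x_1,\dots,x_d]$, where $x_i$ is the symbol of $h_i-1$ for a minimal set of generators $h_i$ of $H$; see \cite[Chapter 7]{DDMS}.

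A non-zero map from $M$ to the skew field of fractions of $\Lambda$ would give, after clearing denominators, a non-zero map to $\Lambda$. So $M$ is torsion by Proposition \ref{prop:measure}. It is therefore a quotient of a finite direct sum of modules $\Lambda/\xi\Lambda$ with $\xi\ne0$. By Shapiro's lemma,
$$
\delta(F_n)=\dim\bigl(M\otimes_\Lambda\Q_p[H/H_n]\bigr).
$$
It suffices to bound the corank of each $\xi$ on $\Q_p[H/H_n]$, and for this we may assume $\xi\notin p\Lambda$. Let $P\ne0$ be the symbol of $\xi$ modulo $p$. As $(h_i-1)^{p^n}$ vanishes in $\F_p[H/H_n]$, the corank is at most
$$
\dim_{\F_p}\F_p[x_1,\dots,x_d]/(P,x_1^{p^n},\dots,x_d^{p^n})\le(\deg P)\,p^{(d-1)n}.
$$
Here we counted the monomials with all exponents below $p^n$ that are not divisible by the leading monomial of $P$.

$(2)\Rightarrow(3)$ is clear.

$(3)\Rightarrow(1)$. Suppose that $\WL$ fails, and take $\xi$ from Proposition \ref{prop:measure}. Let $W$ be given by Lemma \ref{lem:rank} for the class of representations with finite image. For large $n$ the group $H_n$ acts trivially on $W$, and then $V=\Q_p[G/H_n]$ satisfies $V\otimes W\cong V^{\dim W}$. Hence $\delta(F_n)=h^2(F,V)\ge[F_n:F]/\dim W$.
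\end{proof}

We record two consequences. First, $\WL$ does not depend on $S$. Secondly, if $F_\infty\subseteq F'_\infty$ are towers over $F$ with $[F'_\infty:F_\infty]$ finite, then $\WL$ for $F'_\infty$ implies $\WL$ for $F_\infty$. Indeed, the layers can be chosen so that $F_n\subseteq F'_n$ with bounded index, and then $\delta(F_n)\le\delta(F'_n)$.

\subsection{Symmetric powers and duality.}
Let $\rho:G_{F,S}\to\GL_2(L)$ have Zariski dense projective image. Assume that it is de Rham above $p$, with distinct Hodge--Tate weights for each embedding of $F$ into $\Qbar_p$. Let $H^1_f$ denote the Bloch--Kato Selmer group.

\begin{lem}\label{lem:duality}
Let $j\ge1$ and $W=V_j\otimes\chi$, where $\chi$ is a character of $G_{F,S}$ with $\chi^2=1$. Assume that $H^0(F_v,W(1))=0$ for all finite $v\in S$. Then
$$
h^2(F,W)\le\dim H^1_f(F,W)+\sum_{v\mid\infty}\dim H^0(F_v,W)-j\,[F:\Q].
$$
\end{lem}

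\begin{proof}
The representation $W$ is self-dual, so $H^2(F_v,W)=0$ for all $v\in S$ by local duality. By Poitou--Tate duality, $H^2(G_{F,S},W)$ is then dual to the space of classes in $H^1(G_{F,S},W(1))$ that are trivial at all $v\in S$. These classes lie in $H^1_f(F,W(1))$. Thus $h^2(F,W)\le\dim H^1_f(F,W(1))$.

As $W$ is irreducible of dimension greater than $1$, neither $W$ nor $W(1)$ has global invariants. The duality formula for Selmer groups \cite[II.2.2]{FPR} therefore reads
$$
\dim H^1_f(F,W)-\dim H^1_f(F,W(1))=\sum_{v\mid p}\dim t_v-\sum_{v\mid\infty}\dim H^0(F_v,W),
$$
where $t_v=D_{\mathrm{dR}}(W|_{G_{F_v}})/\mathrm{Fil}^0$. For each embedding of $F$, the Hodge--Tate weights of $W$ are the numbers $am$ with $-j\le a\le j$, for some $m\ne0$. Hence $\sum_{v\mid p}\dim t_v=j\,[F:\Q]$.
\end{proof}

The local hypothesis follows from purity. Suppose that the Weil--Deligne representation of $W$ at $v$ is pure of weight $0$, possibly after a finite extension of $F_v$. For $W(1)$, the Frobenius eigenvalues on the kernel of the monodromy operator then have weight at most $-2$, so $H^0(F_v,W(1))=0$. This applies to $v\mid p$ as well.

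\subsection{Proof of Theorem \ref{thm:real}.}
Assume for now that $K$ is a CM field. Let $F$ be its maximal totally real subfield and $\eta$ the quadratic character of $K/F$. By hypothesis $\rho$ comes from a representation of $G_F$, which we also call $\rho$. We choose $S$ so that $\rho$ and $\eta$ are unramified outside $S$, and put
$$
W_j=V_j\otimes\eta^{j+1}\qquad(j\ge1).
$$

We need the following theorem. A subgroup of $\GL_n(\OO_L)$ is \emph{enormous} if, for each simple submodule $X$ of its adjoint representation, it contains an element with $n$ distinct eigenvalues in $L$ one of whose eigenprojections $e$ satisfies $\operatorname{tr}(eX)\ne0$.

\begin{thm}[{Newton--Thorne \cite[Theorem A]{NT}}]\label{thm:NT}
Let $K'$ be a CM field with maximal totally real subfield $F'$. Let $r$ be a $p$-adic representation attached to a regular algebraic, conjugate self-dual, cuspidal automorphic representation of $\GL_n$ over $K'$. If $r(G_{K'(\mu_{p^\infty})})$ is enormous, then $H^1_f(F',\ad r)=0$.
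\end{thm}

Here a complex conjugation $c\in G_{F'}$ acts on $\ad r$ by $X\mapsto-X^*$. The adjoint $X^*$ is taken for the pairing $\langle\ ,\ \rangle$ that expresses the conjugate self-duality of $r$.

\begin{prop}\label{prop:vanishing}
We have $h^2(F,W_j)=0$ for all $j\ge1$.
\end{prop}

\begin{proof}
Put $s=\Sym^j\rho$. It belongs to a regular, irreducible, totally odd, polarized compatible system over $F$. By \cite[Theorem 5.4.1]{BLGGT}, such a system becomes automorphic over a finite totally real extension $F'$ of $F$. Put $K'=KF'$. By quadratic base change \cite{AC} and \cite[Lemma 4.1.4]{CHT}, a twist $r$ of $s|_{G_{K'}}$ by a character is attached to a regular algebraic, conjugate self-dual automorphic representation over $K'$. The latter is cuspidal because $s|_{G_{K'}}$ is irreducible.

The group $G_{K'(\mu_{p^\infty})}$ contains the commutator subgroup of $G_{K'}$, so its projective image under $\rho$ is still Zariski dense. The simple submodules of
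$$
\ad r=V_0\oplus V_1\oplus\dots\oplus V_j
$$
for this group are thus the $V_i$. By density it has an element with distinct eigenvalues on $r$, and we enlarge $L$ to contain them. In an eigenbasis, the zero weight line of each $V_i$ is spanned by a non-zero diagonal matrix. So the image is enormous, and Theorem \ref{thm:NT} applies.

We now identify the action of $c$. Let $B$ be the $\SL_2$-invariant bilinear form on $\Sym^j$, and let $\dagger$ denote the adjoint for $B$. By Schur's lemma, $\langle v,w\rangle$ is a constant multiple of $B(s(c)v,w)$. Hence $X^*=(s(c)Xs(c)^{-1})^\dagger$. The summand $V_j$ is generated by $N^j$, where $N$ is the image of a non-zero nilpotent element of $\mathfrak{sl}_2$. Since $N^\dagger=-N$, the operation $\dagger$ is $(-1)^j$ on $V_j$. So $c$ acts on $V_j$ as $(-1)^{j+1}$ times conjugation by $s(c)$. In other words, $W_j|_{G_{F'}}$ is a summand of $\ad r$. Restriction from $F$ to $F'$ is injective on Selmer groups, and we conclude that
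$$
H^1_f(F,W_j)=0.
$$

The Weil--Deligne representations of $r$ are pure at all finite places \cite{Car12,Car14}, so Lemma \ref{lem:duality} applies to $W_j$. Since $\rho$ is totally odd, every complex conjugation has trace $(-1)^j$ on $V_j$, and hence trace $-1$ on $W_j$. Its fixed space in $W_j$ has dimension $j$. The upper bound in Lemma \ref{lem:duality} is therefore $0$.
\end{proof}

We regard $K_\infty$ as a tower over $F$. The projectivization of $\rho$ and the character $\eta$ identify its group $G$ with a compact subgroup of $\PGL_2(L)\times\{\pm1\}$, and the $W_j$ are representations of $G$.

\begin{lem}\label{lem:density}
If $\xi\in\Z_p[[G]]$ annihilates $W_j$ for all $j\ge1$, then $\xi=0$.
\end{lem}

\begin{proof}
Choose $\theta\in\Qbar_p$ of degree at least $9$ over $L$, and put $L'=L(\theta)$. For $g=\mat abcd\in\GL_2(L)$ put
$$
P_g(T)=a+bT+cT^3+dT^4,\qquad\varphi(g)=\frac{P_g(\theta)^2}{\det g}.
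$$
This defines a continuous function $\varphi:\PGL_2(L)\to L'$ without zeros. We have $P_g(\theta)=(1,\theta^3)\,g\,(1,\theta)^t$, so $\varphi^j$ is a matrix coefficient of $V_j\otimes_LL'$.

Suppose that $\varphi(g)=\epsilon\varphi(g')$ with $\epsilon=\pm1$. The polynomials $P_g^2/\det g$ and $\epsilon P_{g'}^2/\det g'$ in $L[T]$ have degree at most $8$ and agree at $\theta$, so they are equal. By unique factorization, $P_g$ is a constant multiple of $P_{g'}$. Thus $g=g'$ in $\PGL_2(L)$, and then $\epsilon=1$. We have shown that the function $\psi=\eta\varphi$ is injective on $G$.

The function $\eta\psi^j=\eta^{j+1}\varphi^j$ is a matrix coefficient of $W_j\otimes_LL'$. The hypothesis therefore gives
$$
\int_G\eta\psi\,Q(\psi)\,d\xi=0\qquad\text{for all }Q\in L'[T].
$$
By Kaplansky's theorem the functions $Q(\psi)$ are dense in $C(G,L')$, and $\eta\psi$ is invertible in this ring. Hence $\xi=0$.
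\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Let $K$ be a CM field, and suppose that $\WL$ fails. Proposition \ref{prop:measure}, applied to $K_\infty/F$, gives $\xi\ne0$ with $\rk(\xi\mid W_j)\le h^2(F,W_j)$ for all $j\ge1$. By Proposition \ref{prop:vanishing} this $\xi$ annihilates every $W_j$, contradicting Lemma \ref{lem:density}.

If $K$ is totally real, then $K_\infty$ is totally imaginary because $\rho$ is totally odd. Its compositum with a quadratic CM extension of $K$ satisfies $\WL$ by the case just treated. So does $K_\infty$, by the remark after Proposition \ref{prop:equivalence}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cm}.}
Here $\rho=V_pE$ need not descend to a totally real field, and duality no longer makes $h^2$ vanish. It still bounds $h^2$, which is enough by Lemma \ref{lem:rank}. We use the following case of the main theorem of \cite{AHTW}; see the corollary on elliptic curves in the introduction of that paper.

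\begin{thm}[A'Campo--Hevesi--Thorne--Whitmore]\label{thm:AHTW}
Let $E$ be a non-CM elliptic curve over a CM field $K$, and let $\rho=V_pE$. Then $H^1_f(K,V_j)=0$ for all $j\ge1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:cm}]
Let $S$ contain the places of bad reduction of $E$. The Weil--Deligne representations of $E$ are pure at all finite places, and so are those of the $V_j$. The field $K$ has $[K:\Q]/2$ infinite places, all complex. Lemma \ref{lem:duality} and Theorem \ref{thm:AHTW} give
$$
h^2(K,V_j)\le(2j+1)\frac{[K:\Q]}2-j\,[K:\Q]=\frac{[K:\Q]}2\qquad(j\ge1).
$$

Suppose that $\WL$ fails, and take $\xi$ from Proposition \ref{prop:measure} for $K_\infty/K$. The direct sums of the $V_a$, $a\ge0$, form a class as in Lemma \ref{lem:rank}, since $V_1$ is faithful. Let $W$ be the member that the lemma provides. For $j>a$ we have
$$
V_j\otimes V_a\cong V_{j-a}\oplus V_{j-a+1}\oplus\dots\oplus V_{j+a}.
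$$
So for large $j$, the representation $V_j\otimes W$ is a sum of $\dim W$ representations $V_b$ with $b\ge1$. Therefore
$$
2j+1\le\rk(\xi\mid V_j\otimes W)\le h^2(K,V_j\otimes W)\le\frac{[K:\Q]}2\dim W
$$
for all large $j$, which is absurd.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:defect}]
The field $K[p^n]$ is cut out by $G_K\to\PGL_2(\Z/p^n)$. By \cite{Serre} the group $\Gal(K_\infty/K)$ is open in $\PGL_2(\Z_p)$, so we may take for $H$ a deep enough principal congruence subgroup. For large $n$ the fields $K[p^n]$ are then layers of $K_\infty$, up to a fixed shift of the index. Now apply Theorems \ref{thm:real} and \ref{thm:cm} and Proposition \ref{prop:equivalence}, with $d=3$.
\end{proof}

\section{Further results}\label{section:further}

\subsection{Bounded defect for principal series representations.}
Let $E/K$ be as in Corollary \ref{cor:defect}. Assume that $p$ is odd and that $\Gal(K_\infty/K)=\PGL_2(\Z_p)$; by \cite{Serre} this excludes only finitely many $p$. Let $n\ge2$, and let $\chi:(\Z/p^n)^\times\to\Qbar_p^\times$ be a primitive character. Denote by $\sigma_\chi$ the representation of $\Gal(K[p^n]/K)=\PGL_2(\Z/p^n)$ induced from the character $\mat ab0d\mapsto\chi(a/d)$ of the upper triangular subgroup. Its dimension is $(p+1)p^{n-1}$.

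\begin{thm}\label{thm:artin}
The representation $\sigma_\chi$ is irreducible. Its multiplicity in the Leopoldt kernel of $K[p^n]$, tensored with $\Qbar_p$, is bounded independently of $n$ and $\chi$.
\end{thm}

For comparison, if $K$ is a CM field then the multiplicity of $\sigma_\chi$ in the units is $\frac12[K:\Q](p+1)p^{n-1}$.

\begin{proof}
We compute $\Hom(\sigma_\chi,\sigma_{\chi'})$ for primitive $\chi,\chi'$ by Mackey's formula. The double cosets are represented by $1$, by $\mat0110$, and by $\gamma_i=\mat10{p^i}1$ for $0<i<n$. The first contributes exactly when $\chi'=\chi$, and the second exactly when $\chi'=\chi^{-1}$.

Put $u=1+p^{n-1}$ and $b=p^{n-1-i}$. Conjugation by $\gamma_i$ fixes $\mat u001$ and carries $\mat ub01$ to $\mat1b0u$. If $\gamma_i$ contributed, we would have $\chi(u)=\chi'(u)=\chi(u)^{-1}$. This is impossible, since $\chi(u)$ has odd order $p$. So $\sigma_\chi$ is irreducible, and determines $\chi$ up to inversion.

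The order of $\chi$ is divisible by $p^{n-1}$. Hence $\sigma_\chi$ has at least $\frac12(p-1)p^{n-2}$ distinct conjugates under $\Gal(\Qbar_p/\Q_p)$. They all occur in the Leopoldt kernel with the same multiplicity $m$, since the kernel is defined over $\Z_p$. By Corollary \ref{cor:defect},
$$
m\cdot\tfrac12(p-1)p^{n-2}\cdot(p+1)p^{n-1}\le\delta(K[p^n])=O(p^{2n}),
$$
and so $m$ is bounded.
\end{proof}

\subsection{Further questions.}
Proposition \ref{prop:measure} and Lemma \ref{lem:rank} hold for any tower. What confines us to $\PGL_2$ is the supply of Selmer groups known to vanish. In higher rank, the large algebraic representations of the monodromy group have repeated Hodge--Tate weights, and the theorems of \cite{NT,AHTW} do not give what we would need.

\begin{question}
Does $\WL$ hold for the projective $p$-adic tower of an abelian surface over $\Q$ with geometric endomorphism ring $\Z$?
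\end{question}

Some finite extensions of the towers treated here also escape the argument, because the $V_j$ do not see the centre of $\GL_2$.

\begin{question}
Let $E/K$ be as in Corollary \ref{cor:defect}. Does $\WL$ hold for $K_\infty(E[p])$?
\end{question}

\end{document}
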